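\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{S^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wo}{\mathring W^{m,2}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Capacity matrices and the Wiener criterion]{Capacity matrices and the Wiener criterion of higher order}
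\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a necessary and sufficient condition for the continuity, at a boundary point of an arbitrary domain in $\RR^n$, $2\le n\le 2m+1$, of the derivatives of critical order $[m-n/2+1/2]$ of solutions to the Dirichlet problem for $(-\Delta)^m$. This closes the gap between the sufficient condition and the necessary condition of Mayboroda and Maz'ya. Their capacities are regarded as matrices, and the Wiener series is replaced by a matrix difference equation, which also gives the asymptotics of all solutions.

For $n<2m$ we show that a regular point can become irregular when the complement of the domain is enlarged. Hence neither of the two earlier conditions is a criterion. Finally, for $n=2m-1$ we prove that, up to a linear change of variables, $(-\Delta)^m$ is the only homogeneous operator of order $2m$ with constant coefficients and positive symbol whose solutions have bounded gradients in all bounded domains.
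\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Whether a harmonic function attains its boundary data at a point $O\in\partial\Omega$ depends on how much of the complement of $\Omega$ accumulates at $O$. Wiener \cite{W} made this exact. For $n\ge3$, the point $O$ is regular precisely when
\[
\sum_{j\ge0}2^{j(n-2)}\,{\rm cap}\,(\overline{B_{2^{-j}}}\setminus\Omega)=\infty,
\]
where $B_r$ is the ball of radius $r$ about the origin $O$ and ${\rm cap}$ is the harmonic capacity. In this test every scale contributes a number, and enlarging the complement can only help. We shall see that both features are lost for the derivatives of polyharmonic functions, and that an exact test exists nevertheless.

Consider the problem
\begin{equation}\label{dir}
(-\Delta)^mu=f\ \text{ in }\Omega,\qquad f\in C_0^\infty(\Omega),\qquad u\in\Wo(\Omega),
\end{equation}
where $\Wo(\Omega)$ is the completion of $C_0^\infty(\Omega)$ in the norm $\|\nabla^mu\|_{L^2}$. Here $\Omega\subset\RR^n$ may be any open set in which \eqref{dir} is solvable for all $f$, for instance any bounded one. By Poincar\'e's inequality this means that $\Wo(\Omega)$ embeds in $W^{m,2}_{\rm loc}(\RR^n)$.

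For higher order equations a weak maximum principle holds in smooth domains \cite{Ag} and in three-dimensional Lipschitz domains \cite{PV}, \cite{V}; see the survey \cite{BM}. In general domains, Maz'ya \cite{M} characterized the continuity of $u$ itself by a Wiener series for $n=2m,2m+1,2m+2$ and for $m=2$, $n=7$. Li \cite{Li} has recently shown that this test fails for $m=2$, $n\ge9$ and for $m\ge3$, $n\ge2m+3$.

In low dimensions the natural question concerns derivatives. From now on $2\le n\le 2m+1$, and
\[
\lambda=m-\frac n2+\sigma,\qquad\text{where }\sigma=\frac12\text{ for odd }n\text{ and }\sigma=0\text{ for even }n.
\]
Mayboroda and Maz'ya \cite{MM1}, \cite{MM2} proved that in every bounded domain the solution of \eqref{dir} satisfies
\begin{equation}\label{bdd}
\nabla^\lambda u\in L^\infty(\Omega),
\end{equation}
and that the order $\lambda$ cannot be raised. The point $O\in\partial\Omega$ is called \emph{$\lambda$-regular} if, for every $f\in C_0^\infty(\Omega)$, one has $\nabla^\lambda u(x)\to0$ as $x\to O$, $x\in\Omega$.

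To study this property they introduced in \cite{MM3} the following capacity, whose biharmonic prototype appears in \cite{MT}, \cite{MM1}. Let $Z=\{0,1,\dots,\lambda\}$ for odd $n$. For even $n$, let $Z$ consist of those $p\in\{0,1,\dots,\lambda\}$ which have the parity of $\lambda$. Let $\Pi$ be the space of real sums $P=\sum_{p\in Z}P_p$, where $P_p$ is a spherical harmonic of degree $p$, viewed as a function of $x/|x|$. Writing $C_{r,R}=\{r<|x|<R\}$, put
\begin{equation}\label{cap}
{\rm Cap}_P(K_j)=\inf\Big\{\int|\nabla^mU|^2dx:\ U\in\Wo(C_{2^{-j-2},2^{-j+4}}),\ U=P\text{ near }K_j\Big\},
\end{equation}
where $K_j=\overline{C_{2^{-j},2^{-j+2}}}\setminus\Omega$. Finally, let
\[
\rho_j=1\ \text{ for odd }n,\qquad \rho_j=j\ \text{ for even }n,
\]
and let $\Pi_1$ be the unit sphere of $\Pi$. The main theorem of \cite{MM3} states that
\begin{equation}\label{suf}
\sum_j\rho_j\,2^{-j(2m-n)}\inf_{P\in\Pi_1}{\rm Cap}_P(K_j)=\infty
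\end{equation}
is sufficient for $\lambda$-regularity, and that
\begin{equation}\label{nec}
\inf_{P\in\Pi_1}\sum_j\rho_j\,2^{-j(2m-n)}\,{\rm Cap}_P(K_j)=\infty
\end{equation}
is necessary. The two conditions agree when $\lambda=0$. For $m=2$, $n=3$, an example in \cite{MM1} shows that \eqref{suf} is not necessary. As far as we know, no criterion has been available for any $\lambda\ge1$, and it has not been decided whether \eqref{nec} is one.

Our starting point is that ${\rm Cap}_P(K_j)$ is a quadratic form in $P$. We turn it into an operator by means of a particular scalar product. Set
\begin{equation}\label{ab}
a_{pk}=p+\frac n2-m+2k,\qquad b_p=\prod_{\substack{0\le k\le m-1\\ |a_{pk}|\ne\sigma}}(a_{pk}^2-\sigma^2)>0,
\end{equation}
and equip $\Pi$ with
\[
\ip PQ=\sum_{p\in Z}b_p\int_{\Sp}P_pQ_p\,d\omega,\qquad |P|^2=\ip PP .
\]
For example, if $m=2$, $n=3$ and $P=c_0+c\cdot x/|x|$, then $|P|^2=8\pi(c_0^2+|c|^2)$. The \emph{capacity matrices} of $\Omega$ at $O$ are the self-adjoint operators $A_j\ge0$ on $\Pi$ defined by
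\[
\ip{A_jP}P=2^{-j(2m-n)}\,{\rm Cap}_P(K_j),\qquad j\ge0 .
\]
For sequences $(P_j)_{j\ge0}$ in $\Pi$ we consider the equation
\begin{equation}\label{rec}
\cD P_j+A_jP_j=0\quad(j\ge1),\qquad
\cD P_j:=\begin{cases}P_j-P_{j-1},& n\text{ odd},\\ 2P_j-P_{j-1}-P_{j+1},& n\text{ even}.\end{cases}
\end{equation}
The role of the partial sums of the Wiener series is taken by the operators $X_j$ given by
\begin{equation}\label{X}
\begin{aligned}
&X_1=I,\quad X_{j+1}=(I+A_j)\cdots(I+A_2)(I+A_1),&& n\text{ odd},\\
&X_0=0,\quad X_1=I,\quad X_{j+1}=(2I+A_j)X_j-X_{j-1},&& n\text{ even}.
\end{aligned}
\end{equation}

Our principal result is the following criterion.

\begin{theorem}\label{main}
Let $m\ge1$, $2\le n\le2m+1$ and $O\in\partial\Omega$. The following are equivalent:
\begin{enumerate}
\item[(i)] $O$ is $\lambda$-regular with respect to $\Omega$ and $(-\Delta)^m$;
\item[(ii)] every bounded solution of \eqref{rec} tends to zero;
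\item[(iii)] $|X_jP|/\rho_j\to\infty$ as $j\to\infty$, for every $P\in\Pi\setminus\{0\}$.
\end{enumerate}
The same holds if the $A_j$ are replaced by any self-adjoint operators $A_j'$ with $C^{-1}A_j\le A_j'\le CA_j$, where $C$ is independent of $j$.
\end{theorem}

Thus, as in the classical test, the capacities need only be known up to constants. Equation \eqref{rec} also describes what happens at an irregular point.

\begin{theorem}\label{asym}
In the setting of Theorem~\ref{main}, for every solution $u$ of \eqref{dir} there is a bounded solution $(P_j)$ of \eqref{rec} such that
\begin{equation}\label{as}
\lim_{j\to\infty}\big\|2^{j\lambda}u(2^{-j}x)-|x|^\lambda P_j(x)\big\|_{W^{m,2}(C_{1,4})}=0 .
\end{equation}
Conversely, for every bounded solution of \eqref{rec} there is $f\in C_0^\infty(\Omega)$ for which \eqref{as} holds.
\end{theorem}

Both halves of the theorem of \cite{MM3} follow; see Corollary~\ref{series}. Condition \eqref{nec} is what remains of (iii) if one keeps only the terms of $X_j$ that are linear in the $A_i$. These terms do not suffice, because the capacity matrices need not commute.

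\begin{theorem}\label{nonmon}
Let $2\le n<2m$, that is, $\lambda\ge1$. There are bounded domains $\Omega_1\subset\Omega_2$, each a ball with $O$ and a sequence of points tending to $O$ removed, such that $O$ is $\lambda$-regular for $\Omega_2$ but not for $\Omega_1$.
\end{theorem}

Conditions \eqref{suf} and \eqref{nec} persist when the complement grows. Therefore $\Omega_1$ satisfies \eqref{nec}, and $\Omega_2$ violates \eqref{suf}. So for every $\lambda\ge1$, \emph{condition \eqref{nec} is not sufficient and condition \eqref{suf} is not necessary}. For the same reason, $\lambda$-regularity is not equivalent to the divergence of any series of monotone set functions of the complement.

One may ask whether the theory extends to other elliptic operators. When $n=2m-1$, so that $\lambda=1$, even \eqref{bdd} holds for no essentially different operator.

\begin{theorem}\label{rigid}
Let $m\ge2$, $n=2m-1$, and let $L=(-1)^m\sum_{|\alpha|=2m}c_\alpha\partial^\alpha$ have real constant coefficients, with $L(\xi):=\sum c_\alpha\xi^\alpha>0$ for $\xi\ne0$. The solution $u\in\Wo(\Omega)$ of $Lu=f$ has bounded gradient for every bounded domain $\Omega$ and every $f\in C_0^\infty(\Omega)$ if and only if $L(\xi)$ is the $m$-th power of a quadratic form.
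\end{theorem}

For instance, the gradient bound of \cite{MM1} for $\Delta^2$ in $\RR^3$ is false for $\partial_1^4+\partial_2^4+\partial_3^4$. We do not treat general operators in other dimensions.

Let us comment on the proofs. We use two ideas from \cite{M}, \cite{MM2}, \cite{MM3}: the positivity of $(-\Delta)^m$ with the weights $|x|^{-1}$ and $\log|x|^{-1}$, of which we include a short proof, and the construction of an irregular solution by gluing capacitary test functions. The new step is to follow the component of $|x|^{-\lambda}u$ in $\Pi$ from one scale to the next. Suitable averages of this component satisfy \eqref{rec} up to an error. The error is not smaller than the main term, but it is square summable in the norm dual to the capacity, and such errors do not affect the asymptotics (Lemma~\ref{stab}). Reductions of elliptic equations to finite-dimensional dynamical systems are known for perturbations of the coefficients; see Kozlov and Maz'ya \cite{KM} and Maz'ya and McOwen \cite{MMc}. Here the perturbation is an arbitrary closed set, and nothing is assumed to be small.

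\section{Weighted inequalities for the polyharmonic operator}

The letters $C,c$ denote positive constants depending only on $m$ and $n$, unless the context indicates otherwise, and $\approx$ denotes a two-sided estimate with such constants. Elements of $\Wo(\Omega)$ are extended by zero. We take $\nabla^m$ to be the full tensor of derivatives, so that the scalar product of $\Wo(\Omega)$ is the form of $(-\Delta)^m$.

We identify $\RR^n\setminus\{O\}$ with the cylinder $\RR\times\Sp$ through
\[
t=\log_2(2/|x|),\qquad\omega=x/|x|.
\]
Then $K_j=\{|t-j|\le1\}\setminus\Omega$, and the larger annulus in \eqref{cap} is $\{|t-j|<3\}$. For a function $v$ on the cylinder, $v_p(t,\cdot)$ is the projection of $v(t,\cdot)$ onto the spherical harmonics of degree $p$. To treat both parities together, put
\[
\begin{array}{lllll}
d=1,&\rho(t)=1,&D(\tau)=\tau,&\gamma_k(t)=\mathbf 1_{\{t\le k\}}&\quad\text{for odd }n,\\[2pt]
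d=2,&\rho(t)=t,&D(\tau)=-\tau^2,&\gamma_k(t)=\min\{t,k\}&\quad\text{for even }n.
\end{array}
\]

If $Y$ is a spherical harmonic of degree $p$, then $\Delta(|x|^sY)=(s-p)(s+p+n-2)|x|^{s-2}Y$. Iterating, we find
\[
(-\Delta)^m(|x|^\lambda v)=(\log2)^{-d}|x|^{\lambda-2m}\cL v,\qquad(\cL v)_p=\cL_p(\partial_t)v_p,
\]
where
\begin{equation}\label{symbol}
\cL_p(\tau)=(\log2)^d\prod_{k=0}^{m-1}\Big(a_{pk}^2-\Big(\sigma-\frac\tau{\log2}\Big)^2\Big).
\end{equation}
Note that $a_{pk}=p-\lambda+\sigma+2k$ and $a_{p,m-1}\ge\sigma$. Thus $|a_{pk}|=\sigma$ for exactly one $k$ if $p\in Z$, and for no $k$ if $p\notin Z$. All the other $|a_{pk}|$ are at least $\sigma+1$. Consequently
\begin{equation}\label{factor}
\cL_p(\tau)=\cM_p(\tau)D(\tau),\qquad\cM_p(0)=b_p,\qquad p\in Z,
\end{equation}
where $\cM_p$ is a polynomial, which is even when $n$ is even. This is the origin of the weights $b_p$.

Let $I_j=(j-4,j+4)$, let $\|v\|_j$ be the norm of $v$ in $W^{m,2}(I_j\times\Sp)$, and set
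\[
[v]_j=\min_{Q\in\Pi}\|v-Q\|_j,\qquad\cN(v)^2=\sum_{j\ge1}\rho_j[v]_j^2,\qquad\tn v^2=\sup_{j\ge1}\|v\|_j^2+\cN(v)^2 .
\]
By Poincar\'e's inequality on $I_j$, for $v$ supported in $\{t\ge10\}$ we have
\begin{equation}\label{N}
\cN(v)^2\approx\sum_{(p,s)}(1+p)^{2(m-s)}\int_\RR\|\partial_t^sv_p\|_{L^2(\Sp)}^2\,\rho\,dt .
\end{equation}
The sum is over all $p\ge0$ and $0\le s\le m$, except the pairs with $p\in Z$, $s=0$.

For $v,w\in W^{m,2}_{\rm loc}(\RR\times\Sp)$, one of which has compact support, let
\[
\ell(v,w)=\int_\RR\int_{\Sp}\cL v\;w\,d\omega\,dt,
\]
understood by duality. The coefficient of $\tau^s$ in $\cL_p$ is $O((1+p)^{2m-s})$. Hence
\begin{equation}\label{cont}
|\ell(v,w)|\le C\|v\|_j\|w\|_j\quad\text{if $v$ or $w$ has compact support in }I_j\times\Sp .
\end{equation}
By \eqref{factor}, if $w$ has compact support, $Q\in\Pi$, and $q(t)$ is a polynomial of degree less than $d$, then
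\begin{equation}\label{null}
\ell(qQ,w)=\ell(w,qQ)=0 .
\end{equation}

The next lemma is the weighted positivity theorem of \cite{MM2}.

\begin{lemma}\label{pos}
If $z\in W^{m,2}(\RR\times\Sp)$ has compact support in $\{t\ge10\}$, then $\ell(z,\rho z)\ge c\,\cN(z)^2$.
\end{lemma}

\begin{proof}
We may assume $z$ smooth. If $n$ is even, then $\cL_p(\tau)=\sum_{s=0}^mc_{ps}(-\tau^2)^s$. Here $c_{p0}=0$ for $p\in Z$, and $c_{ps}\approx(1+p)^{2(m-s)}$ in all other cases. For $y\in C_0^\infty(\RR)$ we have $\int(-\partial_t^2)^sy\cdot ty\,dt=\int t\,|y^{(s)}|^2dt$. It remains to use \eqref{N}.

Let $n$ be odd, and put $\tau=i\xi\log2$ with $\xi>0$. The $k$-th factor in \eqref{symbol} equals
\[
\big(|a_{pk}|-\tfrac12+i\xi\big)\big(|a_{pk}|+\tfrac12-i\xi\big),\qquad\text{and its argument is}\quad\int_{|a_{pk}|-1/2}^{|a_{pk}|+1/2}\frac{\xi\,ds}{s^2+\xi^2}.
\]
The half-integers $|a_{pk}|$, $0\le k<m$, are distinct, because $a_{pk}+a_{pk'}$ is odd. So the intervals of integration do not overlap. They lie in $[\alpha,\beta]$, where $\alpha=\min_k|a_{pk}|-\frac12\ge0$ and $\beta=\max_k|a_{pk}|+\frac12$. Therefore
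\[
0\le\arg\cL_p(\tau)\le\arg\big((\alpha+i\xi)(\beta-i\xi)\big)<\frac\pi2,\qquad
\frac{\operatorname{Re}\cL_p(\tau)}{|\cL_p(\tau)|}\ge\frac{\alpha\beta+\xi^2}{\sqrt{(\alpha^2+\xi^2)(\beta^2+\xi^2)}} .
\]
If $p\notin Z$, then $\alpha\approx\beta\approx1+p$, and we get $\operatorname{Re}\cL_p(\tau)\ge c(1+p+\xi)^{2m}$. If $p\in Z$, then $\alpha=0$ and $|\cL_p(\tau)|\approx\xi(1+\xi)^{2m-1}$, so $\operatorname{Re}\cL_p(\tau)\ge c\,\xi^2(1+\xi)^{2m-2}$. The real part is even in $\xi$, and the claim follows from Plancherel's theorem and \eqref{N}.
\end{proof}

Fix an even function $\phi\in C_0^\infty(-\frac14,\frac14)$ with $\phi\ge0$ and $\int\phi=1$. Put $\phi_k(t)=\phi(t-k)$ and $\theta_k=\phi*\gamma_k$, $k\ge1$. Then $D(-\partial_t)\theta_k=\phi_k$. Moreover, $0\le\theta_k\le\rho$ for $t\ge1$, and each derivative of $\theta_k$ of positive order is bounded uniformly in $k$.

\begin{lemma}\label{weight}
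There is $C_0>0$ such that the weights $\psi_k=\theta_k+C_0\rho$ satisfy
\[
\ell(z,\psi_kz)\ge c\,\big(\|z\|_k^2+\cN(z)^2\big),\qquad k\ge1,
\]
for all $z$ as in Lemma~\ref{pos}. In particular, $\tn z^2\le C\sup_k\ell(z,\psi_kz)$.
\end{lemma}

\begin{proof}
Let $z$ be smooth. By \eqref{N}, the degrees $p\notin Z$ contribute $O(\cN(z)^2)$ to $\ell(z,\theta_kz)$.

For $p\in Z$ the polynomial $\cL_p$ has no constant term. Hence $2y\,\cL_p(\partial_t)y-\cL_p(\partial_t)(y^2)$ is a linear combination of products $y^{(i)}y^{(i')}$ with $i,i'\ge1$ and $i+i'\le2m$. After multiplying by $\theta_k$ and integrating by parts, we may assume that both orders lie between $1$ and $m$. Such terms are again controlled by \eqref{N}. Since $\cL_p(-\partial_t)\theta_k=\cM_p(-\partial_t)\phi_k$, we obtain
\[
\ell(z,\theta_kz)\ge\frac12\sum_{p\in Z}\int_\RR\|z_p\|^2_{L^2(\Sp)}\,\cM_p(-\partial_t)\phi_k\,dt-C\cN(z)^2 .
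\]
Choose $Q\in\Pi$ with $\|z-Q\|_k=[z]_k$. As $\int\cM_p(-\partial_t)\phi_k\,dt=b_p$, the first term on the right is at least
\[
\tfrac12|Q|^2-C|Q|[z]_k-C[z]_k^2\ge c\|z\|_k^2-C[z]_k^2 .
\]
Now add a large multiple of the inequality of Lemma~\ref{pos}.
\end{proof}

\section{Local behavior of solutions near a boundary point}

Let $\cH$ be the space of those $u\in\Wo(\Omega)$ which satisfy $(-\Delta)^mu=0$ in $\Omega\cap\{t>N\}$ for some integer $N$. It contains all solutions of \eqref{dir}. We always write $v=|x|^{-\lambda}u$. The results of this section are versions of estimates in \cite{MM2}, \cite{MM3}, in the form that we need.

\begin{proposition}\label{apriori}
Let $O\notin\Omega$, and let $u\in\Wo(\Omega)$ be polyharmonic in $\Omega\cap\{t>N\}$. Then
\[
\sup_{j\ge N}\|v\|_j\le C\|v\|_N\qquad\text{and}\qquad\cN(v)<\infty .
\]
\end{proposition}

\begin{proof}
A dilation reduces the matter to $N=10$. Let $u_i$ be the orthogonal projection of $u$ onto $\Wo(\Omega\cap\{t<i\})$, and let $v_i=|x|^{-\lambda}u_i$. These subspaces increase and have dense union, so $u_i\to u$. Also, $u_i$ is polyharmonic in $\Omega\cap\{10<t<i\}$.

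Take a smooth $\chi(t)$ equal to $0$ for $t\le11$ and to $1$ for $t\ge12$, and let $z=\chi v_i$. Then $\ell(v_i,\chi\psi_kz)=0$. Hence $\ell(z,\psi_kz)$ is the pairing of $[\cL,\chi]v_i$ with $\psi_kz$. The commutator is supported in $11\le t\le12$, so this pairing is at most $C\|v_i\|_{10}^2$, uniformly in $k$. Lemma~\ref{weight} gives $\tn{\chi v_i}\le C\|v_i\|_{10}$. Letting $i\to\infty$ we get $\tn{\chi v}\le C\|v\|_{10}$, which implies both claims.
\end{proof}

\begin{proposition}\label{point}
Let $O\in\partial\Omega$ and $u\in\cH$. Then $\nabla^\lambda u(x)\to0$ as $x\to O$, $x\in\Omega$, if and only if $\|v\|_j\to0$ as $j\to\infty$.
\end{proposition}

\begin{proof}
Let $N$ be so large that $u$ is polyharmonic in $\Omega\cap\{t>N-1\}$. For $x\in\Omega$, let $y$ be a nearest point of $\partial\Omega$, let $r=|x-y|$, and let $v^y=|\cdot|^{-\lambda}u(y+\cdot)$. If $x$ is close to $O$, then so is $y$, and Proposition~\ref{apriori} applies to $u(y+\cdot)$. Together with the interior estimate it gives
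\[
|\nabla^\lambda u(x)|^2\le Cr^{-n-2\lambda}\int_{|x'-x|<r/2}u^2\,dx'\le C\sup_{j\ge N}\|v^y\|_j^2\le C\|v^y\|_N^2 .
\]
By continuity of translations, $\limsup_{x\to O}|\nabla^\lambda u(x)|\le C\|v\|_N$ for all large $N$. This proves the ``if'' part.

Conversely, suppose that $\nabla^\lambda u(x)\to0$. The function $\nabla^\lambda u$ vanishes almost everywhere outside $\Omega$. By Sobolev's theorem the derivatives of order less than $\lambda$ are continuous and vanish at $O$. Hence $u=o(|x|^\lambda)$, and the $L^2(I_j\times\Sp)$ norm of $v$ tends to zero. Also $[v]_j\to0$, by Proposition~\ref{apriori}. Since $\Pi$ is finite-dimensional, it follows that $\|v\|_j\to0$.
\end{proof}

\begin{lemma}\label{dense}
For every $u\in\cH$ and $\eps>0$ there is a solution $\tilde u$ of \eqref{dir}, for some $f\in C_0^\infty(\Omega)$, such that $\limsup_j\||x|^{-\lambda}(u-\tilde u)\|_j\le\eps$.
\end{lemma}

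\begin{proof}
The functional $g=(-\Delta)^mu$ on $\Wo(\Omega)$ vanishes near $O$. So $g=\chi g$ for a smooth $\chi$ which equals $0$ near $O$ and $1$ outside a small ball. By the Hahn--Banach theorem there are $g_i\in C_0^\infty(\Omega)$ tending to $g$ in the dual of $\Wo(\Omega)$. Then $f_i=\chi g_i\to g$ as well, and the corresponding solutions $u_i$ tend to $u$ in $\Wo(\Omega)$. Apply Proposition~\ref{apriori} to $u-u_i$, with $N$ independent of $i$.
\end{proof}

\section{Capacity matrices and the difference equation}

\subsection{Properties of the capacity}

Let $G=\{|t-j|<3\}$, and let $\zeta_j(t)=\zeta(t-j)$, where $\zeta\in C_0^\infty(-3,3)$ equals $1$ on $[-2,2]$. Then ${\rm Cap}_P(K_j)$ is the squared distance in $\Wo(G)$ from $\zeta_jP$ to the subspace $\Wo(G\setminus K_j)$. So it is a quadratic form in $P$, and smooth test functions suffice in \eqref{cap}. By scaling and Friedrichs' inequality,
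\begin{equation}\label{capcyl}
\ip{A_jP}P\approx\inf\big\{\|U\|_j^2:\ U\in C_0^\infty(\{|t-j|<3\}),\ U=P\text{ near }K_j\big\}.
\end{equation}
\emph{We use nothing about the self-adjoint operators $A_j$ except \eqref{capcyl}.} This accounts for the last assertion of Theorem~\ref{main}. In particular, $0\le A_j\le CI$. Put
\[
\widehat A_j=A_{j-1}+A_j+A_{j+1}.
\]

\begin{lemma}\label{caplem}
Let $j\ge1$ and $Q\in\Pi$.
\begin{enumerate}
\item[(a)] If $|x|^\lambda w\in\Wo(\Omega)$, then $\ip{A_jQ}Q\le C\|w-Q\|_j^2$.
\item[(b)] For every $\delta>0$ there is $U\in C_0^\infty(I_j\times\Sp)$ such that $U=Q$ near $\{|t-j|\le\frac32\}\setminus\Omega$ and $\|U\|_j^2\le C\ip{\widehat A_jQ}Q+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $w\in C_0^\infty(\Omega)$, use the test function $\zeta_j(Q-w)$ in \eqref{capcyl}. The general case follows by density.

(b) For $i=j-1,j,j+1$ take an almost optimal test function $U_i$ for $\ip{A_iQ}Q$. Take also $\chi_i\in C_0^\infty(i-1,i+1)$, with derivatives bounded independently of $j$, such that $\sum_i\chi_i(t)=1$ for $|t-j|\le\frac74$. Each $\chi_i(U_i-Q)$ belongs to $C_0^\infty(\Omega)$. Hence $U=\sum_i\chi_iU_i$ has the required properties.
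\end{proof}

\subsection{Solutions and approximate solutions}

For a sequence $R=(R_j)$ in $\Pi$ put
\[
\cE_j(R)=|R_j-R_{j-1}|^2+\ip{A_jR_j}{R_j}.
\]
The identity $2\ip{a-b}a=|a|^2-|b|^2+|a-b|^2$ and the bound $A_j\le CI$ give
\begin{gather}
\cD(|R|^2)_j+\cE_j(R)\le2\ip{\cD R_j+A_jR_j}{R_j},\qquad j\ge1,\label{kato}\\
\ip{\widehat A_jR_j}{R_j}\le C\big(\cE_{j-1}(R)+\cE_j(R)+\cE_{j+1}(R)\big),\qquad j\ge2.\label{hat}
\end{gather}

\begin{lemma}\label{energy}
If $P=(P_j)$ is a bounded solution of \eqref{rec}, then $|P_j|$ is nonincreasing and $\sum_{j\ge1}\rho_j\cE_j(P)\le|P_0|^2$.
\end{lemma}

\begin{proof}
Let $y_j=|P_j|^2$. By \eqref{kato}, $\cE_j(P)\le-\cD y_j$. For odd $n$ it suffices to sum. For even $n$ the sequence $y_j$ is convex and bounded, hence nonincreasing, and
\[
-\sum_{j=1}^Mj\,\cD y_j=y_0-y_M+M(y_{M+1}-y_M)\le y_0.\qedhere
\]
\end{proof}

We identify two bounded sequences in $\Pi$ if their difference tends to zero, and give the quotient space the norm $\limsup_j|P_j|$. The classes of bounded solutions of \eqref{rec} form a subspace $\cB$. It is finite-dimensional, and therefore closed.

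\begin{definition}
A bounded sequence $(P_j)$ is an \emph{approximate solution} if there are $\eps_j\ge0$ with $\sum\rho_j\eps_j^2<\infty$ such that, for all large $j$,
\begin{equation}\label{approx}
|\ip{\cD P_j+A_jP_j}Q|\le\eps_j\ip{\widehat A_jQ}Q^{1/2}\qquad\text{for all }Q\in\Pi .
\end{equation}
\end{definition}

\begin{lemma}\label{stab}
Every approximate solution differs from a bounded solution of \eqref{rec} by a sequence tending to zero.
\end{lemma}

\begin{proof}
Let $F_j=\cD P_j+A_jP_j$, let $N$ be large, and put $\delta_N^2=\sum_{j>N}\rho_j\eps_j^2$. For $M>N+1$ consider the square linear system
\[
\cD R_j+A_jR_j=F_j\quad(N<j<M),\qquad R_j=0\quad\text{for all other }j .
\]
Suppose that $R$ solves it. Multiply \eqref{kato} by $w_j=\gamma_k(j)+\rho_j$, which lies between $\rho_j$ and $2\rho_j$, and sum over $j\ge1$. Summation by parts gives $\sum_jw_j\cD(|R|^2)_j=|R_k|^2$. By \eqref{approx} and \eqref{hat},
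\[
|R_k|^2+\sum_j\rho_j\cE_j(R)\le4\sum_{j>N}\rho_j\eps_j\ip{\widehat A_jR_j}{R_j}^{1/2}\le C\delta_N\Big(\sum_j\rho_j\cE_j(R)\Big)^{1/2}.
\]
Thus $|R_k|\le C\delta_N$ for all $k$. The same computation shows that the homogeneous system has only the zero solution, so $R$ exists.

Letting $M\to\infty$ along a subsequence, we get a sequence $R$ with $\sup_j|R_j|\le C\delta_N$ such that $P-R$ satisfies \eqref{rec} for $j>N$. The $j$-th equation determines the term of index $j-1$ from the later ones. So, after finitely many terms are changed, $P-R$ is a bounded solution of \eqref{rec}. Hence the class of $P$ is within $C\delta_N$ of $\cB$. Since $\delta_N\to0$ and $\cB$ is closed, it belongs to $\cB$.
\end{proof}

\begin{lemma}\label{equiv}
Conditions {\rm(ii)} and {\rm(iii)} of Theorem~\ref{main} are equivalent.
\end{lemma}

\begin{proof}
The sequence $|X_jP|/\rho_j$, $j\ge1$, is nondecreasing. For odd $n$ this is clear. For even $n$, every solution $(y_j)$ of \eqref{rec} satisfies
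\[
|y_{j-1}|+|y_{j+1}|\ge|(2I+A_j)y_j|\ge2|y_j|,
\]
so $|y_j|$ is convex; apply this to $X_jP$, which vanishes at $j=0$. Thus $X_j$ is invertible for $j\ge1$, and by Dini's theorem (iii) is equivalent to $\rho_j\|X_j^{-1}\|\to0$.

For odd $n$ the solutions of \eqref{rec} are $P_j=(X_{j+1}^*)^{-1}P_0$. They are all bounded, and the lemma follows.

Let $n$ be even. If $x_j=X_jP$ and $(y_j)$ is any solution, then the Wronskian is constant:
\begin{equation}\label{wr}
\ip{x_{j+1}}{y_j}-\ip{x_j}{y_{j+1}}=\ip P{y_0},\qquad j\ge0 .
\end{equation}
Suppose that $y$ is bounded. Fix $j\ge1$ and take $P=X_j^{-1}y_j$, so that $x_j=y_j$. Then
\[
\ip{x_{j+1}}{x_j}\ge2|x_j|^2-|x_{j-1}||x_j|\ge(1+1/j)|y_j|^2,
\]
while $\ip{y_j}{y_{j+1}}\le|y_j|^2$ by Lemma~\ref{energy}. Now \eqref{wr} yields $|y_j|\le j\|X_j^{-1}\|\,|y_0|$. So (iii) implies (ii).

If (iii) fails, there are $P$ with $|P|=1$ and $\kappa>0$ such that $|X_jP|\le\kappa j$ for all $j$. By convexity, the boundary value problem $y_0=P$, $y_J=0$ for \eqref{rec} has at most one solution, hence exactly one. Formula \eqref{wr} with $j=J-1$ gives $|y_{J-1}|\ge1/(\kappa J)$. Convexity then gives
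\[
\frac{J-j}{\kappa J}\le|y_j|\le1,\qquad0\le j\le J .
\]
A subsequential limit as $J\to\infty$ is a bounded solution with $|y_j|\ge1/\kappa$. So (ii) fails.
\end{proof}

\section{Sufficiency of the condition for $\lambda$-regularity}

\subsection{Averages}

We first relate $\cL$ to $\cD$ by exact identities. Let $\eta=\phi*\mathbf 1_{[0,1]}$ for odd $n$, and $\eta=\phi*(1-|t|)_+$ for even $n$. Put $\eta_j(t)=\eta(t-j)$ and $\check\eta_j(t)=\eta(j-t)$. These functions are supported in $|t-j|\le\frac54$, and $\sum_{j\in\mathbb Z}\eta_j=1$. Differentiation gives
\begin{equation}\label{spl}
D(-\partial_t)\check\eta_j=\cD\phi_j,\qquad D(\partial_t)\sum_j\eta_jP_j=\sum_j\phi_j\,\cD P_j,
\end{equation}
where $\cD$ acts on the index $j$. Define $S_j^\pm v\in\Pi$ by
\[
S_j^\pm v=\sum_{p\in Z}\frac1{b_p}\int_\RR v_p(t,\cdot)\,\cM_p(\pm\partial_t)\phi_j(t)\,dt .
\]
Recall that $\phi$ is even, that $\cM_p(0)=b_p$, and that $\cM_p$ is even when $d=2$. Hence, for $Q\in\Pi$ and any polynomial $q(t)$ of degree less than $d$,
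\begin{equation}\label{S}
S_j^\pm(qQ)=q(j)Q,\qquad|S_j^\pm v|\le C\|v\|_j,\qquad\|v-S_j^\pm v\|_j\le C[v]_j .
\end{equation}
The third relation follows from the first two. From \eqref{factor} and \eqref{spl} we obtain
\begin{align}
\ell(v,\check\eta_jQ)&=\ip{\cD(S^-v)_j}Q,\label{flux1}\\
\ell\Big(\sum_j\eta_jP_j,\,w\Big)&=\sum_j\ip{\cD P_j}{S_j^+w}\qquad\text{for compactly supported }w.\label{flux2}
\end{align}

\subsection{From polyharmonic functions to the difference equation}

\begin{proposition}\label{down}
For every $u\in\cH$ there is a bounded solution $(P_j)$ of \eqref{rec} such that $\|v-P_j\|_j\to0$.
\end{proposition}

\begin{proof}
Put $\widetilde P_j=S_j^-v$. By Proposition~\ref{apriori} and \eqref{S}, this sequence is bounded, and
\[
\|v-\widetilde P_j\|_j\le C[v]_j,\qquad\sum\rho_j[v]_j^2<\infty .
\]
By Lemma~\ref{stab}, it suffices to verify \eqref{approx} for $\widetilde P$ with $\eps_j=C[v]_j$.

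Let $Q\in\Pi$ and take $U$ from Lemma~\ref{caplem}(b). Then $\check\eta_j(Q-U)\in C_0^\infty(\Omega)$, so $\ell(v,\check\eta_j(Q-U))=0$ for all large $j$. By \eqref{flux1}, \eqref{null} and \eqref{cont},
\[
|\ip{\cD\widetilde P_j}Q|=|\ell(v,\check\eta_jU)|=|\ell(v-\widetilde P_j,\check\eta_jU)|\le C[v]_j\|U\|_j .
\]
Letting $\delta\to0$ in Lemma~\ref{caplem}(b), we get $|\ip{\cD\widetilde P_j}Q|\le C[v]_j\ip{\widehat A_jQ}Q^{1/2}$. Next, Lemma~\ref{caplem}(a) gives
\[
|\ip{A_j\widetilde P_j}Q|\le\ip{A_j\widetilde P_j}{\widetilde P_j}^{1/2}\ip{A_jQ}Q^{1/2}\le C[v]_j\ip{\widehat A_jQ}Q^{1/2}.
\]
These two estimates prove \eqref{approx}.
\end{proof}

Propositions~\ref{down} and \ref{point} show that (ii) implies (i) in Theorem~\ref{main}. Proposition~\ref{down} also contains the first half of Theorem~\ref{asym}.

\section{Necessity of the condition for $\lambda$-regularity}

\subsection{From the difference equation to polyharmonic functions}

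\begin{proposition}\label{up}
For every bounded solution $(P_j)$ of \eqref{rec} and every $\eps>0$ there is $u\in\cH$ such that $\limsup_j\|v-P_j\|_j\le\eps$.
\end{proposition}

\begin{proof}
We may assume $|P_0|\le1$. Put
\[
\eps_j^2=|P_j-P_{j-1}|^2+\ip{\widehat A_jP_j}{P_j}+2^{-j}.
\]
By Lemma~\ref{energy} and \eqref{hat}, $\sum\rho_j\eps_j^2\le C$.

\emph{Step 1. A function with the right boundary values.} Lemma~\ref{caplem}(b) provides smooth functions $U_j$ with $\|U_j\|_j\le C\eps_j$ and $\eta_j(P_j-U_j)\in C_0^\infty(\Omega)$. Set
\[
T=\sum_{j\ge12}\eta_j(P_j-U_j).
\]
For $j\ge17$ we have $T-P_j=\sum_{|i-j|\le5}\eta_i(P_i-P_j-U_i)$ on $I_j\times\Sp$. Therefore
\begin{equation}\label{T}
[T]_j\le\|T-P_j\|_j\le C\sum_{|i-j|\le5}\eps_i .
\end{equation}

We claim that $|x|^\lambda T\in\Wo(\Omega)$. For any $w$, the integral of $|\nabla^m(|x|^\lambda w)|^2$ over the annulus $\{t\in I_j\}$ is at most $C2^{-2\sigma j}\|w\|_j^2$. If $n$ is even, then $|x|^\lambda Q$ is a polynomial of degree less than $m$ for each $Q\in\Pi$, so $\|w\|_j$ may be replaced here by $[w]_j$. In either case, for $w$ supported in $\{t\ge10\}$,
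\[
\int|\nabla^m(|x|^\lambda w)|^2dx\le C\Big(\sup_j\|w\|_j^2+\sum_j[w]_j^2\Big).
\]
Apply this to the partial sums of $T$, which lie in $C_0^\infty(\Omega)$. Their norms $\|\cdot\|_j$ are uniformly bounded. Moreover, each of them equals $T$ or $0$ on $I_j\times\Sp$ for all but a bounded number of $j$. By \eqref{T}, the partial sums of $|x|^\lambda T$ are bounded in $\Wo(\Omega)$, and the claim follows by weak compactness.

\emph{Step 2. The error.} Let $N\ge20$ and $\delta_N^2=\sum_{j\ge N-2}\rho_j\eps_j^2$. Suppose that $z$ has compact support in $\{t\ge N\}$ and that $|x|^\lambda z\in\Wo(\Omega)$. We show that
\begin{equation}\label{err}
|\ell(T,\psi_kz)|\le C\delta_N\tn z,\qquad k\ge1 .
\end{equation}
By \eqref{flux2} and \eqref{rec},
\begin{equation}\label{sum}
\ell(T,\psi_kz)=-\sum_{j\ge N-2}\Big(\ip{A_jP_j}{S_j^+(\psi_kz)}+\ell(\eta_jU_j,\psi_kz)\Big).
\end{equation}
Fix $j$, and write $\psi_k=q+h$ on $I_j$ as follows. If $|j-k|\ge5$, let $h=0$. Otherwise let $h=\theta_k-\theta_k(k)$. In both cases $q$ is a polynomial of degree less than $d$, and
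\[
\|q\|_{C^m(I_j)}\le C\rho_j,\qquad\|h\|_{C^m(I_j)}\le C .
\]
Choose $Q\in\Pi$ with $\|z-Q\|_j=[z]_j$. On $I_j\times\Sp$ we then have $\psi_kz=qQ+w$, where $w=q(z-Q)+hz$ and
\[
\|w\|_j\le C\mu_j,\qquad\mu_j:=\rho_j[z]_j+\mathbf 1_{\{|j-k|\le4\}}\|z\|_j .
\]
By \eqref{null} and \eqref{cont},
\[
|\ell(\eta_jU_j,\psi_kz)|=|\ell(\eta_jU_j,w)|\le C\eps_j\mu_j .
\]
By \eqref{S}, $S_j^+(\psi_kz)=q(j)Q+S_j^+w$. Lemma~\ref{caplem}(a) gives $\ip{A_jQ}Q^{1/2}\le C[z]_j$. Hence
\[
|\ip{A_jP_j}{S_j^+(\psi_kz)}|\le\eps_j\Big(|q(j)|\ip{A_jQ}Q^{1/2}+C\|w\|_j\Big)\le C\eps_j\mu_j .
\]
Inserting these bounds in \eqref{sum} and using the Cauchy--Schwarz inequality, we get \eqref{err}.

\emph{Step 3. The correction.} Let $W$ and $W_M$ be the orthogonal projections of $|x|^\lambda T$ onto $\Wo(\Omega\cap\{t>N\})$ and $\Wo(\Omega\cap\{N<t<M\})$, respectively. Then $W_M\to W$ as $M\to\infty$, and $u=|x|^\lambda T-W$ belongs to $\cH$.

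Put $z=|x|^{-\lambda}W_M$. We have $\cL(T-z)=0$ in $\Omega\cap\{N<t<M\}$, and $\psi_kz$ is a limit in $W^{m,2}$ of test functions on this set. Thus $\ell(z,\psi_kz)=\ell(T,\psi_kz)$. Lemma~\ref{weight} and \eqref{err} give $\tn z^2\le C\delta_N\tn z$, and $\tn z$ is finite because $z$ has compact support. Letting $M\to\infty$, we obtain $\sup_j\||x|^{-\lambda}W\|_j\le C\delta_N$. With \eqref{T} this yields
\[
\limsup_j\|v-P_j\|_j\le C\delta_N,
\]
which is at most $\eps$ for large $N$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{asym}]
As $u$ runs over the solutions of \eqref{dir}, the classes of the sequences $(S_j^-v)$ form a linear space. By Proposition~\ref{down} and \eqref{S} it is contained in $\cB$. By Proposition~\ref{up} and Lemma~\ref{dense} it is dense in $\cB$. As $\cB$ is finite-dimensional, the two spaces coincide. Since $\|v-S_j^-v\|_j\to0$, every bounded solution $(P_j)$ of \eqref{rec} therefore satisfies $\|v-P_j\|_j\to0$ for some solution of \eqref{dir}. This completes the proof of Theorem~\ref{asym}.

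By Proposition~\ref{point}, it also shows that (i) implies (ii). The converse was proved in the preceding section, and Lemma~\ref{equiv} gives the equivalence with (iii).
\end{proof}

In particular, we recover the theorem of \cite{MM3}, with a weaker sufficient condition.

\begin{corollary}\label{series}
Condition \eqref{nec} is necessary for $\lambda$-regularity. The following condition, which is implied by \eqref{suf}, is sufficient:
\[
\sum_{j\ge1}\rho_j\Big(|P_j-P_{j-1}|^2+2^{-j(2m-n)}\,{\rm Cap}_{P_j}(K_j)\Big)=\infty\quad\text{whenever $|P_j|=1$ for all }j .
\]
\end{corollary}

\begin{proof}
Suppose that $\sum\rho_j\ip{A_jP}P<\infty$ for some $P\ne0$. Then the constant sequence $P$ is an approximate solution, with $\eps_j=\ip{A_jP}P^{1/2}$, and (ii) fails by Lemma~\ref{stab}. Next, suppose that a bounded solution $(P_j)$ does not tend to zero. By Lemma~\ref{energy}, $|P_j|$ is bounded below and the displayed series converges for the sequence $P_j/|P_j|$.
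\end{proof}

\section{Failure of monotonicity}

In this section $\lambda\ge1$. For $\omega\in\Sp$ let
\[
E_\omega=\{P\in\Pi:\ \nabla^kP(\omega)=0\text{ for }0\le k<\lambda\},
\]
and let $\pi_\omega$ be the orthogonal projection of $\Pi$ onto $E_\omega$. The space $E_\omega$ is not trivial, since it contains $(e\cdot x/|x|)^\lambda$ for $e\perp\omega$. On the other hand, $\bigcap_\omega E_\omega=\{0\}$. Rotations act on $\Pi$ smoothly and isometrically, and they permute the spaces $E_\omega$. Therefore
\begin{equation}\label{lip}
\|\pi_\omega-\pi_{\omega'}\|\le C|\omega-\omega'| .
\end{equation}

For a sparse sequence of points the criterion takes a simple form.

\begin{proposition}\label{sparse}
Let $\omega_i\in\Sp$, and let $j_i$ be integers with $j_1\ge4$ and $j_{i+1}\ge j_i^2$. Let $x_i$ be the point with coordinates $(t,\omega)=(j_i+\frac12,\omega_i)$, and let $\Omega=B_8\setminus\{O,x_1,x_2,\dots\}$. Then $O$ is $\lambda$-regular if and only if
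\begin{equation}\label{proj}
\lim_{i\to\infty}\pi_{\omega_i}\pi_{\omega_{i-1}}\cdots\pi_{\omega_{N+1}}=0\qquad\text{for every }N\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
Write $\pi_i=\pi_{\omega_i}$ and $J_i=\{j_i,j_i+1\}$. We have $K_j=\{x_i\}$ for $j\in J_i$, and $K_j$ is empty for all other $j\ge0$.

For $j\in J_i$ the kernel of $A_j$ is $E_{\omega_i}$. Indeed, it is contained in $E_{\omega_i}$ by the embedding $W^{m,2}\subset C^{\lambda-1}$. Conversely, let $P\in E_{\omega_i}$, and let $\chi\in C_0^\infty(\RR^n)$ equal $1$ near the origin. Since $2\lambda\ge2m-n$, the test functions $\chi((x-x_i)/r)P(x)$ stay bounded in $W^{m,2}$ as $r\to0$, and so they tend weakly to zero. Suitable convex combinations tend to zero in norm, so ${\rm Cap}_P(K_j)=0$.

By invariance under rotations and dilations, $A_j$ is therefore comparable to $I-\pi_i$ for $j\in J_i$, uniformly in $i$. By Theorem~\ref{main} we may take $A_j=I-\pi_i$ for $j\in J_i$, and $A_j=0$ otherwise.

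Suppose that \eqref{proj} fails. Then there is a sequence $(Q_i)_{i\ge N}$ with $Q_i=\pi_iQ_{i-1}$ for $i>N$ which does not tend to zero. We may assume $|Q_N|=1$. By Pythagoras' theorem, $\sum|Q_i-Q_{i-1}|^2\le1$. Put
\[
P_j=Q_N+\sum_{i>N}g_i(j)(Q_i-Q_{i-1}),\qquad
g_i(j)=\begin{cases}\mathbf 1_{\{j\ge j_i\}},&n\text{ odd},\\ \min\{j/j_i,1\},&n\text{ even}.\end{cases}
\]
This sequence is bounded, and $P_j=Q_i+O(1/j_i)$ for $j\in J_i$, $i>N$. Moreover, $\cD P_j$ vanishes except at the indices $j_i$, $i>N$, where it equals $(Q_i-Q_{i-1})/\rho_{j_i}\in E_{\omega_i}^\perp$. So \eqref{approx} holds with
\[
\eps_j=|Q_i-Q_{i-1}|/\rho_{j_i}+C/j_i\quad(j\in J_i),\qquad\eps_j=0\quad\text{otherwise},
\]
and $\sum\rho_j\eps_j^2<\infty$. By Lemma~\ref{stab} and Theorem~\ref{main}, $O$ is not $\lambda$-regular.

Now assume \eqref{proj}, and let $(P_j)$ be a bounded solution of \eqref{rec}. For $j_i<j<j_{i+1}$ it has the form $P_j=Q_i+jQ_i'$. Here $Q_i'=0$ for odd $n$, and $Q_i'=O(1/j_{i+1})$ for even $n$, by boundedness. Thus $Q_i=P_{j_i+1}+O(1/j_i)$. By Lemma~\ref{energy}, the vectors $h_i=(I-\pi_i)Q_i$ satisfy $\sum|h_i|^2<\infty$. Equation \eqref{rec} gives
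\[
Q_i-Q_{i-1}=-\sum_{j\in J_i}\rho_jA_jP_j\in E_{\omega_i}^\perp,\qquad\text{that is,}\qquad Q_i=\pi_iQ_{i-1}+h_i .
\]
Since $h_i\perp E_{\omega_i}$, induction yields
\[
|Q_i-\pi_i\cdots\pi_{N+1}Q_N|^2\le\sum_{N<l\le i}|h_l|^2 .
\]
Letting first $i\to\infty$ and then $N\to\infty$, we see that $Q_i\to0$. As $|P_j|$ is monotone, $P_j\to0$. So $O$ is $\lambda$-regular.
\end{proof}

It remains to use the familiar fact that projections onto a slowly turning subspace almost preserve length; compare, for example, \cite{KoM}.

\begin{proof}[Proof of Theorem~\ref{nonmon}]
Choose $\xi_1,\dots,\xi_s\in\Sp$ with $\bigcap_lE_{\xi_l}=\{0\}$. A vector whose length is preserved by $\pi_{\xi_s}\cdots\pi_{\xi_1}$ lies in every $E_{\xi_l}$. Hence
\begin{equation}\label{contr}
\|\pi_{\xi_s}\cdots\pi_{\xi_1}\|<1 .
\end{equation}
Fix a closed curve of finite length on $\Sp$ which visits $\xi_1,\dots,\xi_s$ in this order, and run through it infinitely many times. On the $\nu$-th lap mark finitely many points, including $\xi_1,\dots,\xi_s$, which divide the curve into arcs of length at most $2^{-\nu}$. List all marked points in order as $\omega_1,\omega_2,\dots$. Then $\sum|\omega_{i+1}-\omega_i|^2<\infty$. Let $\Omega_1$ be the domain of Proposition~\ref{sparse} with these directions and with $j_i=2^{2^i}$.

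For $Q\in E_{\omega_i}$, estimate \eqref{lip} gives
\[
|\pi_{\omega_{i+1}}Q|^2=|Q|^2-|(\pi_{\omega_i}-\pi_{\omega_{i+1}})Q|^2\ge\big(1-C|\omega_{i+1}-\omega_i|^2\big)|Q|^2 .
\]
Starting from a nonzero element of $E_{\omega_N}$ with $N$ large, we see that \eqref{proj} fails. So $O$ is not $\lambda$-regular for $\Omega_1$.

Let $\Omega_2\supset\Omega_1$ be obtained by removing from $B_8$ only $O$ and those $x_i$ which correspond to $\xi_1,\dots,\xi_s$ on each lap. Proposition~\ref{sparse} applies to this subsequence, and \eqref{proj} holds by \eqref{contr}. So $O$ is $\lambda$-regular for $\Omega_2$.
\end{proof}

\section{Other elliptic operators}

We now prove Theorem~\ref{rigid}; constants may depend on $L$. If $L(\xi)$ is the $m$-th power of a quadratic form, a linear change of variables turns $L$ into $(-\Delta)^m$, and \eqref{bdd} applies. Assume from now on that it is not.

Since $2m=n+1$, the integral
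\[
F(x)=(2\pi)^{-n}\int_{\RR^n}\frac{1-\cos x\cdot\xi}{L(\xi)}\,d\xi=c_n\int_{\Sp}\frac{|x\cdot\xi|}{L(\xi)}\,d\xi
\]
converges and defines a norm on $\RR^n$. The function $-F$ is a fundamental solution of $L$, so $F$ is smooth away from $O$. The norm $F$ is not Euclidean. Indeed, away from the origin its Fourier transform is $-1/L(\xi)$, whereas that of a Euclidean norm is a multiple of a quadratic form raised to the power $-(n+1)/2=-m$.

\subsection{A semigroup of projections}

Let $V$ be the space spanned by $F$ and the linear functions, with the norm $\max_{\Sp}|P|$. For $y\ne0$ put
\[
R_y(x)=F(x)+x\cdot\nabla F(y),\qquad\Theta_yP=P-\frac{P(y)}{2F(y)}R_y .
\]
Both depend only on the direction of $y$. As $R_y(y)=2F(y)$, the operator $\Theta_y$ is the projection of $V$ onto $\{P:P(y)=0\}$ along $R_y$. Let $\mathcal T$ consist of the identity and all finite products of the $\Theta_y$.

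We use the Blaschke--Kakutani theorem in the following form (see \cite{K}, \cite{J}, \cite{Am}): \emph{if every hyperplane through the origin of a real normed space of finite dimension at least three is the range of a projection of norm one, then the norm is Euclidean.}

\begin{lemma}\label{orbit}
For every $P\in V\setminus\{0\}$ the orbit $\mathcal TP$ is unbounded.
\end{lemma}

\begin{proof}
The vectors with bounded orbit form an invariant subspace $V_0$. Suppose $V_0\ne\{0\}$. Then $V_0$ contains some $R_y$. The integral formula for $F$ shows that $R_y(y')>0$ unless $y'$ is a nonpositive multiple of $y$. By invariance and continuity, $V_0$ contains all the $R_{y'}$. These span $V$, because $\nabla F$ is odd and its values span $\RR^n$. Thus $V_0=V$, and
\[
\|P\|_*=\sup_{\Theta\in\mathcal T}\max_{\Sp}|\Theta P|
\]
is a norm on $V$ in which every $\Theta_y$ is a contraction.

If $P(y)=0$, then $\Theta_y(P+sR_y)=P$, so $\|P\|_*\le\|P+sR_y\|_*$ for all real $s$. Hence, if $\|\cdot\|_*$ is differentiable at $P$, its differential annihilates $R_y$ for every zero $y\ne0$ of $P$.

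Let $l\ne0$ be a linear function. Choose points of differentiability $P_i\to l$. Their differentials have dual norm one, so we may assume that they converge to a functional $\Lambda\ne0$. Every $y\in\ker l\setminus\{0\}$ is a limit of zeros of the $P_i$, because $l$ changes sign at $y$. Thus $\Lambda(R_y)=0$. Let $b=\Lambda(F)$, and let $w\in\RR^n$ be such that $\Lambda(l')=l'(w)$ for all linear $l'$. We have shown that
\[
b+w\cdot\nabla F(y)=0,\qquad y\in\ker l\setminus\{0\}.
\]
Replacing $y$ by $-y$ gives $b=0$, so $w\ne0$. Also $w\notin\ker l$, since $w\cdot\nabla F(w)=F(w)\ne0$. By convexity, $F(y+sw)\ge F(y)$ for all $y\in\ker l$ and $s\in\RR$. So the projection onto $\ker l$ along $w$ has norm one. As $n\ge3$, the Blaschke--Kakutani theorem shows that $F$ is Euclidean, a contradiction.
\end{proof}

\subsection{Construction of the domain}

We realize the products in $\mathcal T$ by deleting points at widely separated scales. A similar iteration, with a scalar amplification factor, is used by Li \cite{Li} for $(-\Delta)^m$ in high dimensions.

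Equip $H=\Wo(B_1)$ with the scalar product given by the form of $L$. The elements of $H$ are H\"older continuous. If $u\in H$ and $u(a)=0$, Hardy's inequality gives $|x-a|^{k-m}\nabla^ku\in L^2$ for $0\le k\le m$. So cutting $u$ off in a small ball about $a$ changes it arbitrarily little in $H$. Consequently
\[
H_\Sigma:=\{u\in H:\ u|_\Sigma=0\}=\Wo(B_1\setminus\Sigma)
\]
whenever $\Sigma\subset B_{1/4}$ is finite, or consists of $O$ and a sequence tending to $O$.

Take $\chi\in C_0^\infty(B_1)$ equal to $1$ on $B_{1/2}$, a linear function $l_0\ne0$, and put $u_0=\chi l_0$ and $f=Lu_0$. Then $f\in C_0^\infty(B_1\setminus\Sigma)$, and the orthogonal projection $u_\Sigma$ of $u_0$ onto $H_\Sigma$ solves the Dirichlet problem $Lu=f$ in $B_1\setminus\Sigma$. We call $P\in V$ the \emph{principal part} of $u$ if $u(x)=P(x)+o(|x|)$ as $x\to O$. Thus $u_{\{O\}}=u_0$ has principal part $l_0$.

\begin{lemma}\label{add}
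Let $\Sigma\ni O$ be finite, let $u_\Sigma$ have principal part $P$, and let $y=r\omega$ with $\omega\in\Sp$ fixed. For small $r>0$ the function $u_{\Sigma\cup\{y\}}$ has a principal part. As $r\to0$, this principal part tends to $\Theta_\omega P$, and $u_{\Sigma\cup\{y\}}\to u_\Sigma$ uniformly.
\end{lemma}

\begin{proof}
Let $G$ and $G'$ be the reproducing kernels of $H_\Sigma$ and $H_{\Sigma\setminus\{O\}}$. Near $(O,O)$ the function $h(x,y)=G'(x,y)+F(x-y)$ is continuous and is annihilated by the elliptic operator $L_x+L_y$. Hence it is smooth. Also $h(O,O)=G'(O,O)>0$, and
\begin{equation}\label{GG}
G(x,y)=G'(x,y)-\frac{G'(x,O)G'(O,y)}{G'(O,O)} .
\end{equation}
We have $G'(x,O)-G'(O,O)=O(|x|)$ and $h(x,y)-h(x,O)-h(O,y)+h(O,O)=O(|x||y|)$. Therefore
\[
G(x,y)=F(x)+F(y)-F(x-y)+O(|x||y|),
\]
with a constant depending on $\Sigma$. By \eqref{GG}, for fixed small $y\ne O$ the function $G(\cdot,y)$ is, near $O$, a smooth function plus a multiple of $F$, and it vanishes at $O$. So it has a principal part. By the last display, this principal part is $R_\omega+O(r)$, and $G(y,y)=2rF(\omega)+O(r^2)$. Now
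\[
u_{\Sigma\cup\{y\}}=u_\Sigma-\frac{u_\Sigma(y)}{G(y,y)}\,G(\cdot,y),
\]
and the coefficient of $G(\cdot,y)$ tends to $P(\omega)/(2F(\omega))$. The norm of the subtracted term in $H$ is $|u_\Sigma(y)|\,G(y,y)^{-1/2}=O(r^{1/2})$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{rigid}]
We construct finite sets $\{O\}=\Sigma_0\subset\Sigma_1\subset\cdots$ with $\Sigma_k\setminus\Sigma_{k-1}\subset B_{4^{-k}}$, and points $z_k\in B_1\setminus\{O\}$, such that $u_{\Sigma_k}$ has a nonzero principal part and
\begin{equation}\label{big}
|u_{\Sigma_k}(z_i)|>i\,|z_i|,\qquad1\le i\le k .
\end{equation}
Let $P\ne0$ be the principal part of $u_{\Sigma_{k-1}}$. By Lemma~\ref{orbit} there is $\Theta\in\mathcal T$ with $\max_{\Sp}|\Theta P|>k$. Apply Lemma~\ref{add} once for each factor of $\Theta$, with sufficiently small radii. We obtain $\Sigma_k$ such that the principal part of $u_{\Sigma_k}$ has norm greater than $k$, and the strict inequalities \eqref{big} with $i<k$ are preserved. Then $z_k$ can be chosen near $O$.

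Let $\Sigma=\bigcup_k\Sigma_k$ and $\Omega=B_1\setminus\Sigma$. The spaces $H_{\Sigma_k}$ decrease to $H_\Sigma$, so $u_{\Sigma_k}\to u_\Sigma$ in $H$, and hence uniformly. Thus $u_\Sigma(O)=0$ and $|u_\Sigma(z_i)|\ge i|z_i|$ for all $i$. So $u_\Sigma\in\Wo(B_1)$ is not Lipschitz. As $\Sigma$ has measure zero, $\nabla u_\Sigma\notin L^\infty(\Omega)$.
\end{proof}

\end{document}
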